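\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Trail}{Trail}
\DeclareMathOperator{\hgt}{ht}

\title{Decidability of the factor problem for shifts of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is an algorithm which decides whether one one-dimensional shift of finite type factors onto another. No assumption on irreducibility or entropy is made. We reduce the problem for arbitrary graphs to their irreducible components and a finite condition on the trails between cycles. For components of equal entropy it becomes a question about subquotients of dimension modules, which we decide by a local-global argument. As a consequence, the talented monoids of two essential graphs determine whether one edge shift factors onto the other. In particular, a weak form of Williams' Conjecture holds for all essential graphs: shift equivalent graphs have edge shifts which are factors of each other.
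\end{abstract}
\maketitle

\section{Introduction}

There are two basic ways to compare shifts of finite type. One can ask whether they are conjugate, and one can ask whether the second is a \emph{factor} of the first, that is, its image under a continuous map commuting with the shift. Shifts of finite type are presented by finite graphs, so one would like to answer both questions by a computation. This paper does so for the second question.

For conjugacy, the natural computable invariant is Williams' shift equivalence \cite{LM,KR88}. It carries the same information as the talented monoid of the graph, or the ordered graded Grothendieck group of its Leavitt path algebra \cite{AP,Haz}. It does not determine the shift up to conjugacy \cite{KR99}, and Bilich and Dor-On \cite{BD} have deduced that it does not determine the algebra up to graded Morita equivalence. It does determine both for certain graphs with disjoint cycles, by work of Do, Hazrat and Nam \cite{DHN} and of Ara, Do and Nam \cite{ADN}. The latter paper treats three cycles of pairwise coprime lengths and is our starting point. It shows what makes reducible graphs difficult: the trails between the cycles carry invariants of their own, and graph moves create new trails.

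The factor problem has mostly been studied for irreducible shifts. Marcus \cite{Mar} solved it when the target is a full shift, and Boyle \cite{B83} when the entropies differ. For mixing shifts of equal entropy, Kitchens \cite{Kit} found an obstruction in the Jordan form. Kitchens, Marcus and Trow \cite{KMT} showed that the dimension module of the target must be a subquotient of that of the source, and Ashley \cite{Ash} determined when there is a closing factor map. The general equal entropy case is the subject of \cite[Section 7]{B08}. On the reducible side, Salo and T\"orm\"a \cite{ST} treated countable shifts of Cantor--Bendixson rank two. In dimension at least two the factor problem is undecidable; see \cite{JV}. To our knowledge, no decision procedure was known in dimension one, even for mixing shifts.

Our main result is that \emph{the factor problem is decidable for all one-dimensional shifts of finite type} (Theorem \ref{main}). We also show that the answer depends only on the two talented monoids (Corollary \ref{weak}). Thus the invariant which fails to decide conjugacy does decide factoring.

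The proof has three steps. The first reduces arbitrary graphs to their components (Theorem \ref{reducible}). A factor map can shorten the time spent between two components, and this makes most trails irrelevant. Only those between adjacent cycles have to be counted. The second step is an algebraic criterion for components of equal entropy (Theorem \ref{primitive}), namely the module condition of \cite{KMT} together with a trace condition. Its necessity follows the approach of \cite{Kit,KMT}. For its sufficiency we use polynomial matrices, as in \cite{KOR}, and Harbater's rings of convergent integer power series \cite{Har}.

That criterion is not yet an algorithm. A dimension module may have infinitely many submodules, and the existence of a prescribed subquotient is a nonlinear Diophantine problem. The third step solves this problem (Theorem \ref{subquotient}), extending the theorem of Kim and Roush \cite{KR88} that isomorphism of dimension modules is decidable. We cover the rational solutions by finitely many products of an affine space and a torus, using Spaltenstein's idea \cite{Spa} of removing one composition factor at a time. The affine part is handled by the Chinese remainder theorem, and the torus by class field theory and a theorem of Ax \cite{Ax}.

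Section \ref{sec2} fixes notation and states the results we quote. Sections \ref{sec3}, \ref{sec4} and \ref{sec5} carry out the three steps, and Section \ref{sec6} combines them.

\section{Preliminaries: Graphs, Modules and Codes}\label{sec2}

Our reference for standard facts of symbolic dynamics is \cite{LM}.

\subsection{Graphs and edge shifts}
All graphs $E=(E^0,E^1,s,r)$ are finite. We write $A_E$ for the adjacency matrix, and $X_E$ or $X_{A_E}$ for the space of bi-infinite paths with the shift $\sigma$. A graph is \emph{essential} if it has no sinks or sources. From a list of forbidden words for a nonempty shift of finite type one can compute an essential graph whose edge shift is conjugate to it.

A \emph{code} is a continuous map commuting with the shift. A code between edge shifts is induced by a graph homomorphism once its domain is replaced by a higher block presentation. We write $X\searrow Y$ if every power $\sigma^n$, $n\ge1$, which has a fixed point in $X$ has one in $Y$.

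A \emph{component} of $E$ is a strongly connected component containing an edge. An edge in no component is a \emph{transition edge}. Extending the terminology of \cite{ADN}, a \emph{trail} is a path of transition edges, of positive length, whose first and last vertices, and no others, lie in components. A point of $X_E$ has at most $|E^0|$ transition edges. It has a unique expression $q_0\tau_1q_1\cdots\tau_kq_k$ in which the $\tau_i$ are trails and the $q_i$ are paths in components, possibly single vertices.

\subsection{Dimension modules}
Matrices act on row vectors, and linear maps are composed from left to right. For a square matrix $G$ over $\Z[t]$, let $\cok G$ be its cokernel over $\Z[t,t^{-1}]$. The \emph{dimension module} of an $n\times n$ integer matrix $A$ is $D_A=\cok(I-tA)$. It is the direct limit of $\Z^n$ under $A$. With $V_A=\Q^nA^n$ we identify
\[
D_A=\{v\in V_A\mid vA^k\in\Z^n\text{ for some }k\ge0\},
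\]
where $t$ acts on $V_A$ as the inverse of $A$. For an essential graph $E$, this module is the group completion of the talented monoid $T_E$. Two essential graphs have $\Z$-isomorphic talented monoids if and only if their adjacency matrices are shift equivalent \cite{AP,Haz}.

\subsection{Three known theorems}

\begin{theorem}[Boyle \cite{B83}]\label{boyle}
Let $X$ and $Y$ be mixing shifts of finite type with $X\searrow Y$. Then there is a code $X\to Y$. If $X$ has larger entropy than $Y$, then $Y$ is a factor of $X$.
\end{theorem}

\begin{theorem}[Ashley \cite{Ash}]\label{ashley}
Let $A$ and $B$ be primitive matrices with the same spectral radius. If $D_B$ is a quotient of $D_A$ and $X_A\searrow X_B$, then $X_B$ is a factor of $X_A$.
\end{theorem}

We use Theorem \ref{ashley} only when $D_A\cong D_B$. In that case $A$ and $B$ have the same nonzero eigenvalues, so the conditions on the spectral radius and on periodic points are automatic.

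\begin{theorem}[Ax \cite{Ax}]\label{ax}
It is decidable whether a first-order sentence about valued fields holds in $\Q_p$ for every prime $p$.
\end{theorem}

The statement that a given integer is a unit of the valuation ring is first-order. Hence one can also decide whether a sentence holds in one given $\Q_p$, or in all $\Q_p$ with $p$ above a given bound.

\section{Factor maps between general essential graphs}\label{sec3}

This section reduces the factor problem to the mixing case and a finite search (Theorem \ref{reducible}). Fix essential graphs $E$ and $F$, and a common multiple $P$ of the periods of all their components.

\begin{deff}
Let $\widetilde E$ be the graph with vertex set $E^0\times\Z/P$ and with an edge $(e,n)$ from $(s(e),n)$ to $(r(e),n+1)$ for all $e$ and $n$. A point $x\in X_E$ has the \emph{lift} $(x_i,i)_{i\in\Z}$, and $\sigma$ corresponds to the automorphism $(v,n)\mapsto(v,n-1)$ of $\widetilde E$.

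The components of $\widetilde E$ are the \emph{phases} of $E$. They form a poset $\Pi(E)$ with a $\Z$-action, where $c\ge c'$ if there is a path from $c$ to $c'$. A pair $c>c'$ is \emph{adjacent} if no phase lies strictly between them. It is \emph{rigid} if it is adjacent and both phases are cycles. We write $\Trail(c,c')$ for the set of trails of $\widetilde E$ from $c$ to $c'$.
\end{deff}

Let $X_c$ be the set of points whose lift stays in the phase $c$. Over a component of period $p$ lie $p$ phases, which form one $\Z$-orbit. For each of them $(X_c,\sigma^p)$ is a mixing shift of finite type, presented by the restriction of $A_E^p$ to $\{v\mid(v,0)\in c\}$. We say that $c$ \emph{dominates} a phase $d$ of $F$ if $\sigma^pX_d=X_d$ and $(X_d,\sigma^p)$ is a factor of $(X_c,\sigma^p)$.

These notions are invariant under conjugacy. The sets $X_c$ are the mixing components of $\sigma^P$ on the closure of the periodic points. We have $c\ge c'$ exactly when some point is backward asymptotic to a point of $X_c$ and forward asymptotic to a point of $X_{c'}$. For a rigid pair, $\Trail(c,c')$ is the set of $\sigma^P$-orbits of such points.

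\begin{lemma}\label{extension}
Let $X'\subseteq X_E$ be a subshift containing every $X_c$. Let $f\colon X'\to X_F$ be a code such that $f(X_c)\subseteq X_{\varphi(c)}$ for an order-preserving map $\varphi\colon\Pi(E)\to\Pi(F)$. Then $f$ extends to a code $X_E\to X_F$.
\end{lemma}

\begin{proof}
Let $f$ have a local rule of radius $w$. A vertex in a component lies on closed paths of all large lengths divisible by $P$. So there is $L>w+1$ with the following property: if $(u,i)$ and $(v,j)$ lie in phases $d\ge d'$ of $F$ and $j-i\ge L$, then $F$ has a path of length $j-i$ from $u$ to $v$.

Given $x\in X_E$, call a position $i$ regular if $x_{[i-w-1,i+w+1]}$ occurs in $X'$. On an interval of regular positions the local rule produces a path of $F$. Form the union of the intervals $[i-L,i+L]$ over all positions $i$ of transition edges. Its maximal intervals have bounded length and contain all irregular positions.

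Let $J$ be one of them which contains an irregular position. The windows at the two positions next to $J$ lift to phases $c\ge c'$, so the outputs there lift to $\varphi(c)\ge\varphi(c')$. Fill $J$ with the first path, in a fixed enumeration, which has the right length and joins these outputs. At all remaining positions use the local rule. This defines a code extending $f$.
\end{proof}

\begin{theorem}\label{reducible}
The shift $X_F$ is a factor of $X_E$ if and only if there are a $\Z$-equivariant order-preserving map $\varphi\colon\Pi(E)\to\Pi(F)$ and a $\Z$-equivariant family of maps
\[
\psi\colon\Trail(c,c')\to\Trail(\varphi(c),\varphi(c')),
\]
defined whenever both pairs are rigid, such that the following conditions hold.

$(1)$ For every phase $c$, each positive power of $\sigma$ with a fixed point in $X_c$ has one in $X_{\varphi(c)}$.

$(2)$ Let $d_0>\dots>d_k$, $k\ge0$, be a chain in $\Pi(F)$ with consecutive terms adjacent, and let $\tau_i\in\Trail(d_{i-1},d_i)$. Then there is a chain $c_0>\dots>c_k$ in $\Pi(E)$ such that $\varphi(c_i)=d_i$, each $c_i$ dominates $d_i$, and $\tau_i\in\psi(\Trail(c_{i-1},c_i))$ whenever $c_{i-1}>c_i$ is rigid.
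\end{theorem}

A cycle can only dominate a cycle, so $\psi$ is defined wherever it is used in (2).

\begin{proof}
($\Longrightarrow$) A factor map $f$ sends each $X_c$ into a single set $X_{\varphi(c)}$. By the dynamical descriptions above it induces $\varphi$ and $\psi$, and (1) holds.

Choose $N$ so that, whenever $f(X_c)\ne X_{\varphi(c)}$, the two sets have different sets of words on $[0,N)$. Each $X_d$ contains a periodic point $y^d$ in which every word $y_{[0,N)}$, $y\in X_d$, occurs at a position divisible by $P$. Given the data in (2), take $y\in X_F$ whose lift runs through $d_0,\tau_1,d_1,\dots,d_k$ and which agrees with $y^{d_i}$ on a very long interval $J_i$, for each $i$. Let $f(x)=y$.

Since $x$ has at most $|E^0|$ transition edges, its lift stays in one phase $c_i$ on a subinterval of $J_i$ that is still as long as we wish. Away from the ends of this subinterval, $y$ agrees with a point of the $\sigma^P$-invariant set $f(X_{c_i})$. Hence $\varphi(c_i)=d_i$ and $f(X_{c_i})=X_{d_i}$. If $c_{i-1}>c_i$ is rigid, then between the two subintervals the lift of $x$ runs around $c_{i-1}$, follows a single trail $\tau$, and runs around $c_i$. Thus $\psi(\tau)=\tau_i$.

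($\Longleftarrow$) For one phase $c$ in each $\Z$-orbit, of period $p$ say, Theorem \ref{boyle} gives a code $(X_c,\sigma^p)\to(X_{\varphi(c)},\sigma^p)$. Choose it to be onto if $c$ dominates $\varphi(c)$. By equivariance we obtain a code $f_0$ on $\bigcup_cX_c$. After recoding $E$, we may assume that $f_0$ is induced by a graph homomorphism on the components of $E$.

Consider triples $(u,\tau,v)$, where $\tau$ is a trail of $F$ and $u,v$ are vertices in components of $E$ with $f_0(u)=s(\tau)$ and $f_0(v)=r(\tau)$. Let $c$ and $c'$ be the phases of $(u,0)$ and $(v,|\tau|)$, and let $\tilde\tau$ be the lift of $\tau$ starting at $(s(\tau),0)$. Call the triple \emph{admissible} if $c>c'$ and, when this pair is rigid, $\psi$ is defined on $\Trail(c,c')$ and takes the value $\tilde\tau$.

For each admissible triple choose a point $z\in X_E$ whose lift starts in $c$ and ends in $c'$. In the rigid case let it follow a trail which $\psi$ sends to $\tilde\tau$. We can arrange that these points lie in distinct orbits. Indeed, suppose that $z_1=\sigma^nz_2$ for two rigid triples. Equivariance of $\psi$ gives $\tau_1=\tau_2$ and $P\mid n$. So the phases agree, and as they are cycles, the triples agree. For a pair which is not rigid there are infinitely many orbits to choose from, because one of the two phases has positive entropy or there is a phase between them.

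Let all transition edges of these points lie in $[-W_0,W_0]$. Choose $W>3W_0$ so that the words of radius $W-W_0$ centred at their first transition edges are distinct. Number the components of $E$ by a function $\hgt$ which increases strictly along trails. Let $\Delta$ be a large multiple of $P$. Then each word $z_{[-W,W]}$ extends, inside its first and last components, to a path $\omega(u,\tau,v)$ from $u$ to $v$ of length
\begin{equation}\label{length}
|\tau|+\Delta(\hgt v-\hgt u).
\end{equation}

Let $X'$ consist of all points $x=p_0\omega_1p_1\cdots\omega_kp_k$, $k\ge0$, where the $p_i$ are paths in components and $\omega_i=\omega(u_i,\tau_i,v_i)$. This is a subshift. The expression for $x$ is unique and can be read off locally. Two consecutive transition edges belong to the same $\omega_i$ exactly when their distance is at most $2W_0$, and the word around the first transition edge identifies $\omega_i$. Define
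\[
f(x)=f_0(p_0)\,\tau_1\,f_0(p_1)\cdots\tau_k\,f_0(p_k),
\]
placing the image of an edge of $p_i$ at position $n$ in position $n-\Delta\hgt p_i$. This is consistent by \eqref{length}. The displacement is bounded, so $f$ is a code. Since $P\mid\Delta$, Lemma \ref{extension} extends it to $X_E$.

It remains to show that $f(X')=X_F$. Let $y=q_0\tau_1q_1\cdots\tau_kq_k$, with lift running through $d_0>\dots>d_k$. Insert phases to make consecutive terms adjacent. Keep the lifted trail $\tau_i$ where nothing is inserted, and choose the other trails arbitrarily. Apply (2) and discard the inserted terms. This gives a chain $c_0>\dots>c_k$ in which $c_{i-1}>c_i$ can be rigid only if nothing was inserted there.

As $f_0(X_{c_i})=X_{d_i}$, the path $q_i$ is the image of a path $p_i$ which occupies the same positions and lifts to $c_i$. By equivariance the triples $(r(p_{i-1}),\tau_i,s(p_i))$ are admissible. Joining the $p_i$ by the corresponding paths $\omega_i$ gives a preimage of $y$.
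\end{proof}

If both graphs have disjoint cycles, then condition (1) and domination are automatic, and the criterion is purely combinatorial.

\begin{example}
Two loops joined by $m\ge1$ parallel edges factor onto two loops joined by $n\ge1$ parallel edges exactly when $m\ge n$. In contrast, the edge shifts of
\[
A_n=\begin{pmatrix}1&2&n\\0&1&2\\0&0&1\end{pmatrix},\qquad n\ge0,
\]
are all factors of each other, since the first and last loops are not adjacent. These are meteor graphs of length three in the sense of \cite{ADN}. The matrices $A_0$ and $A_1$ are not shift equivalent, as $I-A_0$ and $I-A_1$ have different cokernels over $\Z$.
\end{example}

\section{Factor maps between primitive graphs}\label{sec4}

We now turn to domination in the case left open by Theorem \ref{boyle}, that of equal entropy. The criterion (Theorem \ref{primitive}) uses the following notion.

\begin{deff}\label{reduction}
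A \emph{reduction} from a $\Q[t]$-module $V$ to a $\Q[t]$-module $V'$ is a homomorphism $\theta$ from a submodule $\dom\theta\subseteq V$ onto $V'$. A reduction from $V_A$ to $V_B$ is \emph{integral} if it maps $D_A\cap\dom\theta$ onto $D_B$.
\end{deff}

To obtain a factor map from a reduction, we first build a factor map with approximately the right determinants, and then correct it.

\subsection{Approximation of polynomial matrices}
A \emph{filtered lattice} is a finitely generated free abelian group $M$ with direct summands $M_0\subseteq M_1\subseteq M$. A map $G$ between filtered lattices, possibly with coefficients in a larger ring, is \emph{filtered} if it respects both subgroups. In adapted bases it is block triangular. Its diagonal blocks $G^{(0)},G^{(1)},G^{(2)}$ are the maps induced on $M_0$, $M_1/M_0$ and $M/M_1$.

Two filtered endomorphisms over $\Z[t]$ are \emph{equivalent} if one can pass between them by multiplying on either side by filtered isomorphisms over $\Z[t]$ and by adding or removing identity summands. Equivalence preserves both $\cok G$ and $\cok G^{(1)}$.

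Fix $0<\varrho<1$. Let $\cR$ be the ring of integer power series with radius of convergence greater than $\varrho$. We give it the norm $\|\sum f_nt^n\|=\sum|f_n|\varrho^n$, in which $\Z[t]$ is dense. The norm of a matrix is the sum of the norms of its entries. Let $z(f)$ be the number of zeros of $f$ in the disc $|t|\le\varrho$, with multiplicity.

Suppose that $f(0)=\pm1$. Then $f$ divides every element of $\cR$ which vanishes at these zeros to at least the same order, since the quotient has integer coefficients and is holomorphic near the disc. In particular, $f$ is a unit if $z(f)=0$.

\begin{lemma}\label{division}
Let $f,g\in\cR$ with $f(0)=\pm1$ and $g\notin f\cR$. Then there is $g'\in g+f\cR$ with $g'(0)=\pm1$ and $z(g')<z(f)$.
\end{lemma}

\begin{proof}
Let $p$ be the monic real polynomial whose zeros are those of $f$ in the disc. Let $b\ne0$ be the real polynomial of degree less than $\deg p$ which interpolates $g$ at these zeros, with multiplicity. For small $\epsilon>0$, the polynomial $b_1=b+\epsilon p$ has $b_1(0)\ne0$. It also has a zero outside the disc, because the coefficients of the monic polynomial $b_1/\epsilon$ become unbounded as $\epsilon\to0$.

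Put $g'=b_1\exp(f\sum_{n\ge0}c_nt^n)$, with $c_0\in\mathbb R$ chosen so that $g'(0)=\pm1$. For $n\ge1$, the coefficient of $t^n$ in $g'$ is $\pm c_n$ plus a function of $c_0,\dots,c_{n-1}$. Choose $c_n\in[0,1)$ to make it an integer. Then $g'\in\cR$ and $z(g')<z(f)$. Moreover $g'-g$ vanishes at the zeros of $f$ in the disc, with multiplicity, so it lies in $f\cR$.
\end{proof}

\begin{lemma}\label{approx}
Let $G$ and $G'$ be filtered endomorphisms of the same lattice, over $\cR$ and over $\Z[t]$ respectively. Suppose that $\det G^{(i)}=\det G'^{(i)}=\delta_i$, where $\delta_i(0)=1$, $z(\delta_0)=z(\delta_2)=0$ and $z(\delta_1)=1$. Then $G$ is a limit of endomorphisms over $\Z[t]$ equivalent to $G'$.
\end{lemma}

\begin{proof}
Consider one diagonal block. Its constant term is invertible over $\Z$, so elementary row operations produce an entry $f$ in the first column with $f(0)=\pm1$. Among all entries obtainable in this way over $\cR$, take one with $z(f)$ minimal. By Lemma \ref{division} it divides the rest of its column, which can therefore be cleared. By induction the block becomes triangular.

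All diagonal entries but at most one are then units. Using them as pivots makes the block diagonal. Signed transpositions and the matrices $\operatorname{diag}(u,u^{-1})$ are products of elementary matrices, so we reach $\operatorname{diag}(\delta_i,1,\dots,1)$.

Every off-diagonal block shares a row or a column with one of the invertible blocks $G^{(0)}$, $G^{(2)}$, and is cleared by filtered elementary operations. The same applies to $G'$. Hence $G=UG'U'$, where $U$ and $U'$ are products of filtered elementary matrices over $\cR$. Now approximate the off-diagonal entry of each factor by a polynomial.
\end{proof}

\subsection{Framed graphs}

\begin{deff}
A \emph{frame} consists of a nonempty finite set $S$, a set $\cU$ of rows in $\{0,1\}^S$ and a set $\cW$ of columns in $\{0,1\}^S$, such that:

$(1)$ $uw=1$ for all $u\in\cU$ and $w\in\cW$;

$(2)$ the supports of the members of $\cU$ cover $S$, and so do those of $\cW$;

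$(3)$ every integer row $v$ with $vw$ independent of $w\in\cW$ lies in $\Z\cU$, and every integer column $c$ with $uc$ independent of $u\in\cU$ lies in $\Z\cW$.

We filter $M=\Z^S$ by $M_1=\Z\cU$ and by the span $M_0$ of the differences of members of $\cU$. Thus $M_1/M_0=\Z$, generated by any $u\in\cU$. A \emph{morphism} of frames is a nonnegative integer matrix which is filtered and induces the identity on $M_1/M_0=\Z$.
\end{deff}

A product of morphisms is a morphism, and so is never zero.

\begin{lemma}\label{generate}
The morphisms between two frames generate the group of all filtered maps between them.
\end{lemma}

\begin{proof}
By (3), the annihilator of $M_0$ is $\Z\cW$, and that of $M_1$ is spanned by the differences of members of $\cW$. Mark the second frame by primes, and let $e_x$ denote a standard basis column. Adapted bases show that the filtered maps are generated by the matrices
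\[
wu',\qquad e_x(u_1'-u_2'),\qquad (w_1-w_2)e_{x'}^{\mathsf T}.
\]
The first is a morphism. The second becomes one on adding $wu_2'$, where $x$ is in the support of $w$. The third becomes one on adding $w_2u'$, where $x'$ is in the support of $u'$.
\end{proof}

\begin{deff}
A \emph{framed graph} $\cG$ is a graph with a frame $(S_i,\cU_i,\cW_i)$ at each vertex $i$, in which each edge $e$ has a length $|e|\ge1$ and is labelled by a morphism $T_e$ from the frame at $s(e)$ to the frame at $r(e)$. On $\bigoplus_i\Z^{S_i}$, let $[e]$ be the matrix with the single nonzero block $t^{|e|}T_e$, and put $A_\cG=\sum_e[e]$.

The \emph{base graph} is obtained by replacing each $e$ by a path of length $|e|$. The \emph{total graph} is obtained from the vertices $(i,x)$, $x\in S_i$, by adding $T_e(x,x')$ paths of length $|e|$ from $(s(e),x)$ to $(r(e),x')$, for all $e,x,x'$.
\end{deff}

Eliminating the interior vertices of these paths shows that the total graph has dimension module $\cok(I-A_\cG)$, and the base graph has $\cok(I-A_\cG^{(1)})$. Every finite path in the base graph lifts to the total graph, since products of labels are nonzero. By compactness, \emph{the edge shift of the base graph is a factor of that of the total graph}.

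The next lemma absorbs small perturbations, even those with negative coefficients.

\begin{lemma}\label{positive}
Let $\eta\in t\mathbb N[t]$ have two consecutive nonzero coefficients and satisfy $\eta(\varrho)>1$. There is $\epsilon\in(0,1)$, depending only on $\eta$ and $\varrho$, with the following property.

Let $\cG$ be a framed graph with strongly connected total graph. Let $H$ be a set of loops at a vertex $h$, all labelled by the identity, with $\sum_{e\in H}t^{|e|}=\eta$. Let $\mathcal A$ be a set of edges of length at least two ending at $h$, and $\mathcal B$ a set of edges starting at $h$, with $H,\mathcal A,\mathcal B$ disjoint. If $d_{ab}\in\Z[t]$ and $\|d_{ab}\|<\epsilon$, then
\[
I-A_\cG-\sum_{a\in\mathcal A,\,b\in\mathcal B}d_{ab}[a][b]
\]
is equivalent to $I-A_{\cG'}$ for a framed graph $\cG'$ whose base and total graphs each have exactly one component.
\end{lemma}

\begin{proof}
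By the Perron--Frobenius theorem there is $n_1\ge1$ such that the coefficient of $t^n$ in $1/(1-\eta)$ is at least $\varrho^{-n}$ for $n\ge n_1$. Put $\epsilon=\varrho^{n_1}$. Then $d_{ab}$ has no terms of degree at most $n_1$, and its $n$th coefficient has modulus at most $\varrho^{-n}$. So for large $m$, the polynomial $\Phi=1+\eta+\dots+\eta^{m-1}$ satisfies $\Phi+d_{ab}\in\mathbb N[t]$ for all $a,b$.

Subdivide each $a\in\mathcal A$ by a new vertex $v_a$ carrying the frame of $h$. The first piece has length $|a|-1$ and label $T_a$, and the second has length one and label $I$. In row $v_a$ put the perturbation $t\sum_bd_{ab}[b]$, where a term $[e]$ with $s(e)=h$ is understood to be moved from row $h$ to row $v_a$. Eliminating the vertices $v_a$ recovers the given matrix, so the new matrix is equivalent to it.

Now add $t\Phi$ times block row $h$ to each block row $v_a$. Since $\Phi(1-\eta)=1-\eta^m$, the result is $I-A'$, where row $v_a$ of $A'$ is the sum of $t\eta^mI$ in column $h$ and
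\[
t\sum_{s(e)=h,\ e\notin H}(\Phi+d_{ae})[e].
\]
Here $e$ runs over edges of the subdivided graph, and $d_{ae}=0$ for $e\notin\mathcal B$. The other rows are those of the subdivided graph. All coefficients are nonnegative, so $A'=A_{\cG'}$ for a framed graph $\cG'$.

Its base graph is strongly connected. In its total graph the old vertices $(i,x)$ still reach one another, and $(v_a,x)$ reaches $(h,x)$. All edges into $v_a$ have the label $T_a$, and one of them starts at an old vertex. Hence $(v_a,x)$ is either a source or reachable from the old vertices. So there is only one component.
\end{proof}

Given frames on disjoint sets $S_i$, their \emph{sum} is the frame on $\bigsqcup S_i$ with $\cU=\bigcup\cU_i$ and $\cW=\{\sum w_i\mid w_i\in\cW_i\}$. Axioms (1), (2) and the first half of (3) are immediate. If $uc=k$ for all $u$, then each block of $c-kw$ is a combination of differences in $\cW_i$, and these are differences in $\cW$. This gives the second half. The \emph{product} is defined by exchanging the roles of rows and columns.

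\begin{example}\label{omega}
Let $\Omega$ be the frame on $\Z/4$ in which $\cU$ has the supports $\{0,2\}$, $\{1,3\}$ and $\cW$ has the supports $\{x,x+1\}$. It is the sum of two products of one-point frames. The groups $M_0$, $M_1/M_0$, $M/M_1$ have ranks $1,1,2$. The four rotations are morphisms. Their sum is the all-ones matrix, which induces zero on $M_0$ and on $M/M_1$.

Fix a finite set of morphisms, containing $I$, which generates the filtered endomorphisms of $\Omega$. Call the list of their products with the four rotations a \emph{packet}, and let $\kappa$ be its size. The sum of a packet induces zero on $M_0$ and $M/M_1$, and so does each morphism $wu$.
\end{example}

Graphs with disjoint cycles will supply the required determinants. For a finite $\Z$-set $Y$, put $\zeta(Y)=\prod_O(1-t^{|O|})$, where $O$ runs over its orbits.

\begin{lemma}\label{cycles}
Let $Y_0\leftarrow Y_1\leftarrow\dots\leftarrow Y_4$ be equivariant surjections of finite $\Z$-sets. There is a framed graph $\mathcal Z$, consisting of disjoint loops, for which the three diagonal blocks of $I-A_{\mathcal Z}$ have determinants
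\[
\frac{\zeta(Y_1)\zeta(Y_3)}{\zeta(Y_0)\zeta(Y_2)},\qquad\zeta(Y_0),\qquad\frac{\zeta(Y_2)\zeta(Y_4)}{\zeta(Y_1)\zeta(Y_3)}.
\]
\end{lemma}

\begin{proof}
Give each point of $Y_4$ the one-point frame. For $i=3,2,1,0$, give each point of $Y_i$ the sum (for $i$ even) or the product (for $i$ odd) of the frames of its preimages. For each orbit in $Y_0$, of length $n$ say, choose a point $y$ in it. Take a vertex with the frame of $y$, and a loop of length $n$ labelled by the permutation $\pi$ which $n\in\Z$ induces on that frame.

In a sum, $M_1$ is the direct sum of the groups $M_1$ of the parts. In a product the same holds for $M_0$. Suppose that an automorphism permutes the parts and fixes $k$ of them. Its traces on $M_0$ and $M/M_1$ are then the sums of those on the fixed parts, with $k-1$ added to the first trace for a sum and to the second for a product.

Let $N_i$ count the points of $Y_i$ over $y$ which are fixed by $nm\in\Z$. It follows that $\pi^m$ has trace $N_1-N_0+N_3-N_2$ on $M_0$ and $N_2-N_1+N_4-N_3$ on $M/M_1$. Now use $\det(I-t^n\pi)=\exp(-\sum_m\tr(\pi^m)t^{nm}/m)$ and multiply over the orbits.
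\end{proof}

\subsection{The criterion}

\begin{theorem}\label{primitive}
Let $A$ and $B$ be primitive matrices with the same spectral radius $\lambda>1$. Then $X_B$ is a factor of $X_A$ if and only if there is an integral reduction $\theta$ from $V_A$ to $V_B$ such that
\begin{equation}\label{trace}
\tr A^n=\tr(A^n|\ker\theta)=0\quad\text{whenever }\tr B^n=0.
\end{equation}
\end{theorem}

\begin{proof}
The condition depends only on $D_A$ and $D_B$, so we may recode freely.

($\Longrightarrow$) Let $A=A_E$ and $B=A_F$, with the factor map induced by a graph homomorphism. Grouping vertices and edges by their images gives $\Z^{E^0}=\bigoplus_{J\in F^0}M_J$ and $A=\sum_{e\in F^1}A_e$, where $A_e\colon M_{s(e)}\to M_{r(e)}$. As the entropies agree, distinct paths with the same endpoints have distinct images \cite[Theorem 8.1.16]{LM}. So products of the $A_e$ have entries $0$ and $1$.

Let $w,w'$ be positive right eigenvectors of $A,B$, and put $m(u)=uw/w'_J$ for $u\in M_J$. Then
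\[
m(u)=\sum_{s(e)=J}\frac{w'_{r(e)}}{\lambda w'_J}\,m(uA_e)
\]
is a convex combination with positive weights. The standard basis vectors and their images under products of the $A_e$ form a finite set. Let $\cU$ be the subset on which $m$ is maximal. Then $uA_e\in\cU$ for $u\in\cU\cap M_{s(e)}$, and so $\cU$ meets every $M_J$.

Let $N_J$ consist of the integer vectors in the rational span of $\cU\cap M_J$. Each $A_e$ maps $N_{s(e)}$ into $N_{r(e)}$ and preserves $m$ there. The groups $m(N_J)$ are infinite cyclic and increase along edges, so they coincide. After scaling, $m$ therefore defines a surjection $\bigoplus N_J\to\Z^{F^0}$ intertwining $A$ and $B$. Passing to direct limits gives an integral reduction. The kernel of the surjection is the direct sum of its intersections with the $M_J$. Hence the trace of $A^n$ on it, as on $\Z^{E^0}$, is a sum over the closed paths of length $n$ in $F$. This proves \eqref{trace}.

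($\Longleftarrow$) \emph{Step 1: the determinants.} Let $A$ have size $n_A$. Pull back $\ker\theta$ and $\dom\theta$ along $\Z^{n_A}\to D_A$. This makes $A$ a filtered endomorphism with $D_{A^{(1)}}\cong D_B$. Put $\delta_i=\det(I-tA^{(i)})$, so that $\delta_1=\det(I-tB)$, and write
\[
\delta_0=\prod_{n\ge1}(1-t^n)^{k_n},\qquad\delta_2=\prod_{n\ge1}(1-t^n)^{l_n}\qquad(k_n,l_n\in\Z).
\]
Fix $\nu\in(1,\lambda)$ larger than the modulus of every eigenvalue of $A$ other than $\lambda$. The numbers $nk_n$ and $nl_n$ arise by M\"obius inversion from the traces of the powers of $A^{(0)}$ and $A^{(2)}$. Hence $|k_n|+|l_n|\le C\nu^n$ for some $C$. If $\tr B^n=0$, then $\tr B^d=0$ for all $d\mid n$, and \eqref{trace} gives $k_n=l_n=0$.

\emph{Step 2: a presentation of $X_B$.} There is a mixing shift of finite type $Z\subset X_B$ with entropy strictly between $\log\nu$ and $\log\lambda$. For example, take a presentation in which some cycle misses some vertex, and require a visit to that vertex in every window of a fixed large length. Choose $n_0$ so that $Z$ has more than $C\nu^n$ orbits of length $n$ for all $n>n_0$.

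Some word of $X_B$ occurs neither in $Z$ nor in a point of period at most $n_0$. After recoding, this word is a vertex $h$. Let $B_0$ be obtained from $B$ by deleting $h$, and let $o_n$ be the number of orbits of length $n$ in $X_{B_0}$. For $n\le n_0$, the number $o_n+k_n+l_n$ counts the orbits of length $n$ in $X_A$. So for all $n$,
\begin{equation}\label{orbits}
o_n+k_n+l_n\ge0,\quad\text{and}\quad k_n=l_n=0\text{ unless }o_d>0\text{ for some }d\mid n.
\end{equation}

Let $q_n$ count the first-return paths of length $n$ at $h$. Such a path can spend any sufficiently long time in $Z$, so $q_n\to\infty$. The series $q=\sum q_nt^n$ satisfies $1-q=\delta_1/\det(I-tB_0)$. The spectral radius $\mu$ of $B_0$ lies in $(\nu,\lambda)$, so it is not an eigenvalue of $B$. Thus $q(t)\to\infty$ as $t\uparrow1/\mu$.

We may therefore fix $\varrho\in(1/\lambda,1/\mu)$ and $N_1$ such that $\eta=\sum_{n\le N_1}\lfloor q_n/\kappa\rfloor t^n$ satisfies the hypotheses of Lemma \ref{positive}. Let $\epsilon$ be the constant given by that lemma. For this $\varrho$ we have $z(\delta_0)=z(\delta_2)=0$ and $z(\delta_1)=1$.

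\emph{Step 3: a framed graph.} Take a vertex, again called $h$, with frame $\Omega$ and with $q_n$ loops of each length $n$. Label them by $\lfloor q_n/\kappa\rfloor$ packets, and label the remaining ones by a morphism $wu$. The sum $Q$ of the matrices $[e]$ of all these loops has entries in $\cR$, and
\[
Q^{(0)}=0,\qquad Q^{(1)}=q,\qquad Q^{(2)}=0.
\]
Let $H$ contain one identity loop from each packet of length at most $N_1$. Fix two packets of some length $N_2>N_1$. Put an identity loop from the first into $\mathcal A$, and put all of the second into $\mathcal B$.

We now introduce parameters $N\ge N_2$ and $j,\ell\ge2$. Keep only the loops of length at most $N$ at $h$, and call their sum $Q_N$. Write $k_n^\pm$, $l_n^\pm$ for positive and negative parts. Let $Y_0$ have $o_n$ orbits of length $n$ for each $n\le N$. Define the other sets by the following operations, carried out for each $n\le N$:
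\begin{itemize}
\item $Y_1$ arises from $Y_0$ by adding $k_n^+$ orbits of length $n$;
\item $Y_2$ arises from $Y_1$ by adding $l_n^+$ orbits of length $n$;
\item $Y_3$ arises from $Y_2$ by replacing $k_n^-$ orbits of length $n$ by orbits of length $nj$;
\item $Y_4$ arises from $Y_3$ by treating $l_n^-$ further orbits of length $n$ in the same way.
\end{itemize}
By \eqref{orbits} this is possible, and there are equivariant surjections $Y_{i+1}\to Y_i$. Lemma \ref{cycles} gives disjoint framed loops with determinants $\xi_1=\prod_{n\le N}(1-t^n)^{o_n}$ and
\[
\xi_0=\prod_{n\le N}(1-t^n)^{k_n}(1-t^{nj})^{k_n^-},\qquad
\xi_2=\prod_{n\le N}(1-t^n)^{l_n}(1-t^{nj})^{l_n^-}.
\]
Add these loops, and $n_A$ isolated vertices with frame $\Omega$. For each vertex $i\ne h$, add finitely many edges of length $\ell$ from $i$ to $h$, and from $h$ to $i$, whose labels generate the respective groups of filtered maps (Lemma \ref{generate}). Put the former into $\mathcal A$ and the latter into $\mathcal B$. Call the result $\cG$. Each matrix position is nonzero in some $wu'$, and hence in one of the chosen generators. So the total graph of $\cG$ is strongly connected.

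For vertices $i,i'$, consider $a\in\mathcal A$ with $s(a)=i$ and $b\in\mathcal B$ with $r(b)=i'$. The products $T_aT_b$ generate the filtered maps $\Z^{S_i}\to\Z^{S_{i'}}$. Indeed, all three ranks of $\Omega$ are positive, so each filtered matrix unit in adapted bases factors through $\Omega$. Also, an integer polynomial of norm less than $\epsilon\varrho^k$ is $t^k$ times a polynomial of norm less than $\epsilon$. Consequently there is $\epsilon_{ii'}>0$ such that every filtered $(i,i')$ block over $\Z[t]$ of norm less than $\epsilon_{ii'}$ has the form
\begin{equation}\label{small}
\sum d_{ab}[a][b],\qquad d_{ab}\in\Z[t],\quad\|d_{ab}\|<\epsilon.
\end{equation}
The number $\epsilon_{hh}$ does not depend on $N$, $j$ or $\ell$.

\emph{Step 4: the correction.} Separate $h$ from the other vertices and write
\[
I-A_\cG=\begin{pmatrix}I-Q_N&-t^\ell U\\-t^\ell U'&\Xi\end{pmatrix}.
\]
The diagonal blocks of $\Xi$ have determinants $\xi_i$, so $\Xi$ is invertible over $\cR$. In an adapted basis for $\Omega$, put
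\[
\Theta=\operatorname{diag}\bigl(\delta_0/\xi_0,\ \det(I-tB_0)/\xi_1,\ \delta_2/\xi_2,\ 1\bigr).
\]
Let $G$ be obtained from $I-A_\cG$ by replacing its $(h,h)$ block with
\[
\Theta(I-Q)+t^{2\ell}U\Xi^{-1}U'.
\]
Taking Schur complements gives $\det G^{(i)}=\delta_i$ for $i=0,1,2$.

We have $\det(I-tB_0)=\prod_n(1-t^n)^{o_n}$ and $\sum_n(|k_n|+o_n+|l_n|)\varrho^n<\infty$. So $\Theta$ is as close to $I$, and $Q_N$ to $Q$, as we wish, if first $N$ and then $j$ is large. Taking $\ell$ large as well, we arrange that the $(h,h)$ block has changed by less than $\epsilon_{hh}$. This fixes $\cG$ and all the $\epsilon_{ii'}$.

Thanks to the $n_A$ extra vertices, we can enlarge $I-tA$ by an identity summand so that it acts on the filtered lattice of $\cG$. By Lemma \ref{approx}, it is equivalent to a polynomial matrix $G'$ so close to $G$ that each block of $I-A_\cG-G'$ has the form \eqref{small}. By Lemma \ref{positive}, $I-tA$ is then equivalent to some $I-A_{\cG'}$.

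Let $A'$ and $B'$ be the adjacency matrices of the unique components of the total and base graphs of $\cG'$. Discarding the other vertices changes neither the edge shifts nor the dimension modules. Hence $D_{A'}\cong D_A$ and $D_{B'}\cong D_B$. The irreducible matrices $A'$ and $B'$ thus have the nonzero eigenvalues of $A$ and $B$, and so they are primitive. Theorem \ref{ashley} supplies the outer maps in a sequence of factor maps $X_A\to X_{A'}\to X_{B'}\to X_B$.
\end{proof}

\section{Subquotients of dimension modules}\label{sec5}

Here we show that the existence of integral reductions is decidable (Theorem \ref{subquotient}). The matrices $A$ and $B$ are now arbitrary square integer matrices.

Both $V_A$ and $V_B$ are modules over a ring $\Q[t]/(\chi)$ with $\chi\ne0$, and we work with finite-dimensional modules over this ring. It is a product of rings $K[z]/(z^n)$, with $K$ a number field. Let $\mathbb K$ be the product of the subfields $K$; it is generated by the semisimple part of $t$.

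For each module $V$ fix a decomposition $V=\bigoplus_jK_j[z]/(z^{n_j})$, with generators $e_j$ and with $n_j$ nondecreasing. The group $T(V)=\prod_jK_j^\times$ acts on $V$ by scalars on the summands.

\begin{deff}
A \emph{family} of reductions from $V$ to $V'$ is a collection
\[
\theta_x=g(x)\theta,\qquad\dom\theta_x=(\dom\theta)g(x)^{-1}\qquad(x\in\Q^d),
\]
where $\theta$ and all $\theta_x$ are reductions, each $g(x)$ is a $\mathbb K$-linear automorphism of $V$, and the entries of $g(x)^{\pm1}$ are rational polynomials in $x$.
\end{deff}

The maps $g(x)$ need not commute with $t$. Since they are $\mathbb K$-linear, the characteristic polynomial of $t$ on $\ker\theta_x$ is constant in a family.

\begin{lemma}\label{families}
One can compute finitely many families such that every reduction from $V$ to $V'$ is $\theta_xy$, for a member $\theta_x$ of one of them and some $y\in T(V')$.
\end{lemma}

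\begin{proof}
The automorphism group of $V$ is the semidirect product of $1+\operatorname{rad}\operatorname{End}(V)$ and a product of general linear groups over number fields. The first factor is an affine space on which inversion is polynomial. In the second, each element is a product of boundedly many elementary matrices and a diagonal matrix. So there is a polynomial map $u$ from some $\Q^d$ to $\operatorname{Aut}(V)$, with $u(x)^{-1}$ also polynomial, such that $\operatorname{Aut}(V)=u(\Q^d)T(V)$. Applied to $V'$, this accounts for the reductions which are isomorphisms.

Call a submodule \emph{standard} if it is the socle of one summand, or is obtained from $V$ by replacing one summand by its radical. We claim that every maximal or simple submodule is carried to a standard one by an automorphism. Only one primary component is involved.

For the kernel of a map $\phi$ onto a simple module, let $i$ be the first index with $\phi(e_i)\ne0$, and replace each later $e_j$ by $e_j-(\phi(e_j)/\phi(e_i))e_i$. A simple submodule is spanned by some $\sum_{j\ge i}x_jz^{n_j-1}e_j$ with $x_i=1$, and we replace $e_i$ by $\sum_{j\ge i}x_jz^{n_j-n_i}e_j$. This proves the claim. Since $T(V)$ preserves the standard submodules, the automorphism may be taken to be some $u(x)$.

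A reduction which is not an isomorphism either has its domain inside a maximal submodule, or is everywhere defined and kills a simple submodule. It therefore has the form $u(x)\alpha\theta'$. Here $\alpha$ is the identity on a standard maximal submodule $V''$, or the map onto the quotient $V''$ by a standard simple submodule, and $\theta'$ is a reduction from $V''$ to $V'$.

By induction on $\dim V$, we have $\theta'=g(x')\theta''y$ for one of finitely many families. As $\mathbb K$ is semisimple, we may identify $V''$ with a $\mathbb K$-linear complement of $\ker\alpha$ in $\dom\alpha$. Extend $g(x')$ to $\tilde g(x')$ on $V$ by the identity on $\ker\alpha$ and on a $\mathbb K$-linear complement of $\dom\alpha$. Then
\[
u(x)\,\alpha\,g(x')\,\theta''=u(x)\tilde g(x')\,\alpha\theta''
\]
is a family with parameter $(x,x')$. Every step is effective.
\end{proof}

Fix a family $\theta_x=g(x)\theta$ from $V_A$ to $V_B$. Write $T=T(V_B)=\mathbb L^\times$, where $\mathbb L=\prod_jK_j$ has maximal order $\cO$. For a prime $p$, put $T_p=(\mathbb L\otimes\Q_p)^\times$, $\cO_p=\cO\otimes\Z_p$ and $D_{A,p}=D_A\otimes\Z_p$. For $x\in\Q_p^d$ and $y\in T_p$, consider the condition
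\begin{equation}\label{local}
\bigl(D_{A,p}\,g(x)\cap(\dom\theta\otimes\Q_p)\bigr)\theta y=D_{B,p}.
\end{equation}
For rational $x$ and $y$, flatness of $\Z_p$ shows that $\theta_xy$ is integral if and only if \eqref{local} holds for every $p$. Let $S_p$ be the set of $y\in T_p$ for which \eqref{local} has a solution $x\in\Q_p^d$.

\begin{lemma}\label{localglobal}
$(1)$ The sets $S_p$ are defined by one first-order formula, independent of $p$.

$(2)$ One can compute $m\ge1$ such that, with $U_p=\{y\in\cO_p^\times\mid y\equiv1\bmod m\}$, we have $S_pU_p=S_p$ for all $p$, and $1\in S_p$ for $p\nmid m$.

$(3)$ Let $y\in T$. Some $\theta_xy$ with $x\in\Q^d$ is integral if and only if $y\in S_p$ for all $p$.
\end{lemma}

\begin{proof}
Let $\Lambda_A$ be the lattice of integer vectors in $V_A$. By Hensel's lemma, $\Lambda_A\otimes\Z_p$ is the direct sum of a part on which $A$ is invertible and a part on which $A^n\to0$. Hence
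\[
D_{A,p}=\Lambda_A\otimes\Z_p+V_p^{\rm nil},
\]
where $V_p^{\rm nil}$ is the $\Q_p$-span of the second part. A vector lies in $V_p^{\rm nil}$ exactly when it is killed by $f(A)$ for a monic $f$ of degree $\dim V_A$ with lower coefficients in $p\Z_p$. This proves (1).

The space $V_p^{\rm nil}$ is the image of an idempotent of $\mathbb K\otimes\Q_p$. Therefore every $\mathbb K$-linear automorphism which preserves $\Lambda_A\otimes\Z_p$ preserves $D_{A,p}$, and likewise for $B$. This applies to $g(x')g(x)^{-1}$ when $x'$ is close to $x$. So \eqref{local} is an open condition on $x$.

Choose $m$ such that $m\cO$ maps $\Lambda_B$ into itself, the entries of $g^{\pm1}$ have coefficients in $\Z[1/m]$ in a basis of $\Lambda_A$, and the lattices $(\Lambda_A\cap\dom\theta)\theta$ and $\Lambda_B$ agree over $\Z[1/m]$. These two lattices generate the modules $(D_A\cap\dom\theta)\theta$ and $D_B$. Then $U_p$ preserves $D_{B,p}$ for every $p$. For $p\nmid m$, condition \eqref{local} holds for all $x\in\Z_p^d$ and $y\in U_p$. This proves (2).

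One implication in (3) is clear. Suppose that $y\in S_p$ for all $p$. For all but finitely many $p$, every $x\in\Z_p^d$ satisfies \eqref{local}. At each other prime the solutions form a nonempty open set. The Chinese remainder theorem gives $x\in\Q^d$ which lies in these open sets and is integral elsewhere.
\end{proof}

A solution $y$ may have to be a nonunit at primes not dividing $m$. So all primes take part in the remaining problem.

\begin{lemma}\label{torus}
It is decidable whether some $y\in T$ lies in every $S_p$.
\end{lemma}

\begin{proof}
Let $C$ be the quotient of the restricted product of the $T_p$ by $T\prod_pU_p$. It is the product of the ray class groups modulo $m$ of the fields $K_j$. Let $e=|C|$, let $c_p\colon T_p\to C$ be the natural map, and put $I_p=c_p(S_p)$. By Lemma \ref{localglobal}(2), the required $y$ exists if and only if
\begin{equation}\label{classes}
\prod_p\gamma_p=1\quad\text{for some }\gamma_p\in I_p,\text{ almost all equal to }1.
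\end{equation}
Ray class groups, ray class fields and their Artin maps are computable \cite{Coh}.

Each $I_p$ is computable. Indeed, $c_p$ is constant on the finitely many cosets of the open subgroup $U_pT_p^e$, where $T_p^e$ is the group of $e$th powers. These cosets have representatives in $T$, and whether $S_p$ meets a given one is decided by Theorem \ref{ax}.

Next we claim that, for each subgroup $H\le C$, the set $c_p^{-1}(H)$ is defined by one computable formula for all $p$ above a computable bound. Let $L_j$ be the ray class field of $K_j$, so that $C=\prod_j\operatorname{Gal}(L_j/K_j)$. Embed all $L_j$ in a Galois number field $L$ with group $\Gamma$. Let $p\nmid m$ be unramified in $L$.

An embedding $\iota\colon L\to\overline\Q_p$ determines a Frobenius element $\phi\in\Gamma$, with fixed field $L'=\iota^{-1}(\Q_p)$. The primes of $K_j$ over $p$ correspond to the orbits of $\langle\phi\rangle$ on the embeddings $K_j\to L$. Suppose that an orbit has length $f$ and contains the restriction of $\beta\in\Gamma$. Then the Artin symbol of its prime is the restriction of $\beta^{-1}\circ\phi^f\circ\beta$ to $L_j$.

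Every generator of $\langle\phi\rangle$ is $\phi^b$ for some $b$ prime to $|\Gamma|$. Using it in place of $\phi$ raises all these symbols to the power $b$, which does not affect whether a product of them lies in $H$. Hence the truth of $c_p(y)\in H$ is determined, computably, by $L'$ and by the valuations of $y$ modulo $e$ at the primes attached to the various orbits.

These data are first-order. The pairs $(L',\iota|L')$ are exactly the subfields of $L$ with an embedding in $\Q_p$ that extends to no larger subfield, and an embedding is specified by a root of a fixed polynomial. The orbits correspond to the primitive idempotents $\varepsilon$ of $\mathbb L\otimes L'$. Finally, $y$ has valuation $n$ modulo $e$ at $\varepsilon$ if and only if $y\varepsilon\in\varpi^na^e\cO_p^\times\varepsilon$ for a uniformizer $\varpi$ of $\Q_p$ and some $a\in\Q_p^\times$. This proves the claim.

Now run two searches in parallel. The first looks for a relation \eqref{classes}; this is possible because $1\in I_p$ for $p\nmid m$. The second looks for a subgroup $H$ and a number $p_0$, above the bound in the claim, such that
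\[
I_p\subseteq H\ \text{ for all }p>p_0,\qquad H\cap\prod_{p\le p_0}I_p=\varnothing,
\]
where the product is taken in $C$. Each pair $(H,p_0)$ can be tested, by the claim and Theorem \ref{ax}. Success of the second search rules out \eqref{classes}.

One of the searches succeeds. Let $H$ be generated by the elements which lie in infinitely many $I_p$. Then $I_p\subseteq H$ for all $p$ above some large $p_0\ge m$. If the second search rejects this pair, then some product $\prod_{p\le p_0}\gamma_p$ with $\gamma_p\in I_p$ lies in $H$. As $H$ is finite, the inverse of this product is a product of generators. These can be taken from the sets $I_p$ of distinct primes $p>p_0$, which gives \eqref{classes}.
\end{proof}

\begin{theorem}\label{subquotient}
There is an algorithm which, given square integer matrices $A$ and $B$, lists the characteristic polynomials of $A$ on $\ker\theta$, as $\theta$ runs over all integral reductions from $V_A$ to $V_B$. In particular, it decides whether an integral reduction exists.
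\end{theorem}

\begin{proof}
Compute the families of Lemma \ref{families}. For each of them, Lemmas \ref{localglobal}(3) and \ref{torus} decide whether some $\theta_xy$ is integral. If so, output the characteristic polynomial of $A$ on its kernel, which depends only on the family.
\end{proof}

\section{Application: The Factor Problem}\label{sec6}

We can now combine Theorems \ref{reducible}, \ref{primitive} and \ref{subquotient} to obtain the main result. We then draw its consequence for Williams' Conjecture.

\begin{theorem}\label{main}
There is an algorithm which, given two one-dimensional shifts of finite type $X$ and $Y$, decides whether $Y$ is a factor of $X$.
\end{theorem}

\begin{proof}
Suppose first that $X=X_A$ and $Y=X_B$ with $A$ and $B$ primitive. The set of $n$ with $\tr B^n=0$ is finite and computable, so $X\searrow Y$ is decidable. The spectral radii $\lambda_A$ and $\lambda_B$ are algebraic numbers and can be compared.

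If $\lambda_B=1$, then $Y$ is a point and the answer is yes. If $\lambda_A<\lambda_B$, the answer is no. If $\lambda_A>\lambda_B$, then by Theorem \ref{boyle} it is yes exactly when $X\searrow Y$. If $\lambda_A=\lambda_B>1$, we apply Theorem \ref{primitive}. Condition \eqref{trace} involves finitely many $n$, and it depends on $\theta$ only through the characteristic polynomial of $A$ on $\ker\theta$. So Theorem \ref{subquotient} decides this case.

In general, the case of an empty shift being trivial, present $X$ and $Y$ by essential graphs $E$ and $F$. By the primitive case we can decide which phases of $E$ dominate which phases of $F$. There are finitely many candidates $(\varphi,\psi)$ in Theorem \ref{reducible}. For each of them, condition (1) consists of relations $\searrow$ between mixing shifts, and condition (2) concerns finitely many chains and trails. We test them all.
\end{proof}

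We make no claim about the running time of this algorithm. Our last result extends the case $D_A\cong D_B$ of Ashley's theorem to arbitrary essential graphs.

\begin{corollary}\label{weak}
Let $E$ and $F$ be essential graphs. If $A_E$ and $A_F$ are shift equivalent, then $X_E$ and $X_F$ are factors of each other. Consequently, for arbitrary essential graphs, the $\Z$-monoids $T_E$ and $T_F$ determine whether $X_F$ is a factor of $X_E$.
\end{corollary}

\begin{proof}
Write $A=A_E$ and $B=A_F$. Let $R$ and $S$ be nonnegative integer matrices with
\[
AR=RB,\qquad SA=BS,\qquad RS=A^\ell,\qquad SR=B^\ell.
\]
Replacing $S$ by $SA^k$, we may assume that $P\mid\ell$ and that $A^\ell$ and $B^\ell$ have positive diagonal entries at all vertices in components. Then $R\otimes I$ and $S\otimes I$ form a shift equivalence between $\widetilde E$ and $\widetilde F$. Join the two graphs by the edges which these matrices describe.

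By the four equations, this does not change reachability within $\widetilde E$ or within $\widetilde F$, and each phase of one graph becomes strongly connected with exactly one phase of the other. We obtain an equivariant isomorphism of posets $\varphi\colon\Pi(E)\to\Pi(F)$. For $c\ge c'$, the equations remain true when restricted to the vertices of the joined graph which lie on paths from $c$ to $c'$.

Take $c=c'$, of period $p$. We find that the primitive matrices presenting $(X_c,\sigma^p)$ and $(X_{\varphi(c)},\sigma^p)$ are shift equivalent. By Theorem \ref{ashley}, $c$ dominates $\varphi(c)$. Also, $c$ is a cycle exactly when $\varphi(c)$ is.

Next take a rigid pair. The restricted graph consists of two cycles joined by $n$ trails, and the cokernel over $\Z$ of the identity minus its adjacency matrix is $\Z\oplus\Z/n$. This group is an invariant of shift equivalence, so corresponding rigid pairs have equally many trails. Since $\Z/P$ acts freely on trails, there is an equivariant family of bijections $\psi$.

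Theorem \ref{reducible} now shows that $X_F$ is a factor of $X_E$, and the converse holds by symmetry. The last assertion follows because the talented monoid determines the shift equivalence class.
\end{proof}

\end{document}
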